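# The Universal Lyapunov Spectrum of Weakly Anharmonic Lattices

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine the form of Lyapunov spectra of oscillators on the simple cubic lattice when quadratic terms dominate the potential. The lattice has $N=L^3$ sites and is kept at temperature $T$ by a heat bath with friction $1/L$. As $T\to0$ and then $L\to\infty$, the spectrum, measured from its centre and divided by $T^2$, converges over the whole range of $i/N$. The limit is given by a variational formula built from four-phonon collision rates. The XY and FPU-$\beta$ models have exactly the same limiting form, and this form is not straight. For the isolated FPU-$\beta$ and single-well lattices, we also prove that the sum of positive exponents per site is $O(T^2|\log T|^3)$ in the thermodynamic limit.

## 1. Introduction

The Lyapunov spectrum of a system with $N$ degrees of freedom records how fast volumes of every dimension grow along an orbit. In large lattices it is observed to approach a function of $i/N$. This function is nearly straight in strongly chaotic chains [1], as it is for suitable random matrices [2].

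Yamaguchi [3] observed a second form in five models on the cubic lattice. After a vertical rescaling chosen for each spectrum, the spectra approximately coincide for $0.4\lesssim i/N\le1$, and they are curved. He traced this universality to the dominance of quadratic terms in the potential. His evidence was numerical, and the curve was not identified.

Later simulations also indicate a limiting rescaled spectrum near the harmonic limit [4], but we know of no formula for it. Analytical estimates for these lattices concern the largest exponent [5], and kinetic equations for the leading growth rate are known in weakly coupled field theories [6]. Whole spectra have been calculated for disordered wires, by assuming that tangent frames are uniformly distributed [7] or by taking noise that treats all channels alike [8,9]. Grabsch's recent exact solution [9] is of the second kind and leaves anisotropic channels open. In an anharmonic lattice the noise is produced by the motion itself, each pair of phonons has its own rate, and the distribution of frames is unknown.

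We obtain three results.

1. With a heat bath whose friction vanishes as $L\to\infty$, we find the entire low-temperature spectrum, including its scale (Theorem 1).
2. We give a necessary and sufficient condition for this spectrum to be straight, and prove that the common spectrum of the XY and FPU models is curved (Theorem 2).
3. Without a bath, and with the volume arbitrarily large at fixed $T$, we prove an upper bound of the same order $T^2$, up to logarithms (Theorem 3).

The main idea is to measure volumes in a metric that gives each phonon its own weight, and to let the weights adapt to the moving subspace. Two rules of adaptation give matching bounds, so the distribution of frames is never needed. We use the perturbed test function method [10], a resonance count like that in [11], and weighted Gram determinants of the kind optimized by Barthe [12] in another setting.

Section 2 introduces the models and collision rates. Section 3 computes the growth of weighted volumes. Section 4 establishes the universal spectrum and its curvature, and section 5 treats isolated lattices. Section 6 discusses the scope of the results. A decay estimate is proved in the Appendix.

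## 2. Models

On $(\mathbb Z/L\mathbb Z)^3$ we consider

$$H=\tfrac12|p|^2+U(q),\qquad U(q)=\sum_xV(q_x)+\sum_{\langle xx'\rangle}W(q_x-q_{x'}).$$

The functions $V,W$ are smooth and even, their derivatives grow at most polynomially, and

$$V(r)=\tfrac{m^2}{2}r^2+\tfrac a4r^4+O(r^6),\qquad W(r)=\tfrac12r^2+\tfrac b4r^4+O(r^6),\qquad (a,b)\ne(0,0).$$

We allow two cases.

- *Pinned:* $m>0$, $V(r)\ge cr^2$ and $W\ge0$.
- *Unpinned:* $V\equiv0$, and either $W(r)\ge cr^2$, or the $q_x$ are angles and $W>0$ outside $2\pi\mathbb Z$. We discard the uniform mode and set $\lambda_N=0$.

In the terminology of [3], XY is unpinned with $b=-1/6$. The 3DFPU model, with any positive harmonic coupling, is unpinned with $b>0$ after a change of units. The single-well model SW has $(m^2,a,b)=(1,1,0)$. The Lorentzian model LO has $(2,-4,0)$, and is covered once its potential is made confining far from the origin.

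In sections 2–4 the motion is

$$dq=p\,dt,\qquad dp=-\nabla U\,dt-\gamma p\,dt+\sqrt{2\gamma T}\,d\mathcal B,\qquad \gamma=1/L, \tag{1}$$

where $\mathcal B$ is Brownian motion and the initial law is the Gibbs measure. Substituting $\delta q=e^{-\gamma t/2}y$ into the linearization gives the Hamiltonian equation

$$\ddot y=-\big(U''(q(t))-\gamma^2/4\big)y. \tag{2}$$

Its exponents are $\pm\lambda_i$ with $\lambda_1\ge\dots\ge\lambda_N\ge0$, and those of (1) are $-\gamma/2\pm\lambda_i$ [13]. We use only their expectations, again written $\lambda_i$, and put $\Sigma_n=\lambda_1+\dots+\lambda_n$.

Let $B_0$ be the identity and $B_1,B_2,B_3$ the forward differences, with symbols $B_j(k)=e^{ik_j}-1$. Put

$$g_0=a,\quad g_1=g_2=g_3=b,\qquad e(k)=\sum_{j=1}^3|B_j(k)|^2,\qquad \omega^2=m^2+e .$$

In the unpinned case, the index $\alpha=0$ and the wave vector $k=0$ are omitted from sums. Integrals over $\mathbb T^3$ use normalized measure, and $\langle\cdot,\cdot\rangle$ is the inner product of $L^2(\mathbb T^3)$. Positive constants $c,C$ do not depend on $L$ or $T$.

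With $\delta_\eta(r)=\eta/[\pi(r^2+\eta^2)]$ and $k''=\mp k-l-k'$, define

$$
\begin{aligned}
S^\pm_\eta(k,l)=\frac{9\pi}{2}\int dk'\;&\frac{\big|\sum_\alpha g_\alpha B_\alpha(\pm k)B_\alpha(l)B_\alpha(k')B_\alpha(k'')\big|^2}{\omega(k)\,\omega(l)\,\omega(k')^2\,\omega(k'')^2}\\
&\times\sum_{\sigma',\sigma''=\pm1}\delta_\eta\big(\omega(l)\pm\omega(k)+\sigma'\omega(k')+\sigma''\omega(k'')\big).
\end{aligned}\tag{3}
$$

These are four-phonon rates of the type used in kinetic theory [14]. The kernel $S^-$ describes scattering of a tangent phonon, and $S^+$ describes creation of a pair.

## 3. Lyapunov spectra at low temperature

In this section we express $\Sigma_n$ through the rates (3). We first describe the fluctuations of $U''$, then take $T\to0$, and finally average over the harmonic motion.

### 3.1. Fluctuations of the Hessian

Put $\varpi=(\omega^2-\gamma^2/4)^{1/2}$. For large $L$ we have $\varpi\asymp\omega$ and $\varpi\ge\gamma$ on all retained modes. Let $\varphi(t)$ be the stationary position process of (1) for the harmonic part of $U$ at unit temperature. The covariance of $(B_\alpha\varphi)_x(t)$ and $(B_{\alpha'}\varphi)_0(0)$, for $t\ge0$, is

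$$c_{\alpha\alpha'}(x,t)=\frac{e^{-\gamma t/2}}N\sum_ke^{ik\cdot x}\frac{B_\alpha\overline{B_{\alpha'}}}{\omega^2}\Big(\cos\varpi t+\frac{\gamma}{2\varpi}\sin\varpi t\Big).$$

For $\mu=(\alpha,x)$ set $\xi_\mu=3g_\alpha[(B_\alpha\varphi)_x^2-c_{\alpha\alpha}(0,0)]$. By Wick's rule, for $\nu=(\alpha',x')$,

$$\Gamma_{\mu\nu}(t):=\mathbb E\,\xi_\mu(t)\xi_\nu(0)=18g_\alpha g_{\alpha'}c_{\alpha\alpha'}(x-x',t)^2=:\Gamma_{\alpha\alpha'}(x-x',t).$$

Parseval's identity and the Appendix give, respectively,

$$\sum_x|\Gamma_{\alpha\alpha'}(x,t)|\le Ce^{-t/L},\qquad \sup_x|\Gamma_{\alpha\alpha'}(x,t)|\le C(1+t)^{-3/2}. \tag{4}$$

With the bounded symbols $\beta_{\alpha\alpha'}=B_\alpha\overline{B_{\alpha'}}/\varpi$, define

$$S_L^\pm(k,l)=\operatorname{Re}\int_0^\infty\!dt\sum_{\alpha,\alpha',x}\Gamma_{\alpha\alpha'}(x,t)\,\beta_{\alpha\alpha'}(\pm k)\beta_{\alpha\alpha'}(l)\,e^{i(l\pm k)\cdot x+i(\varpi(l)\pm\varpi(k))t}. \tag{5}$$

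We identify functions of the discrete wave vectors with step functions on $\mathbb T^3$, and kernels with operators.

**Lemma 1.** *The operators $S_\eta^\pm$, as $\eta\to0$, and $S^\pm_L$, as $L\to\infty$, converge in norm to the same limits $S^\pm$. These are compact, symmetric and positivity preserving. Moreover,*

$$\liminf_{\eta\to0}S_\eta^\pm(k,l)>0\quad\text{for almost every }(k,l). \tag{6}$$

*Proof.* Write (5) on $\mathbb Z^3$, with $\gamma=0$ and an extra factor $e^{-\eta t}$. Summing over $x$ and integrating over $t$ gives (3). The bounds (4) pass to this setting with $L=\infty$.

At fixed $t$, the integrand in (5) has operator norm at most $C\sup|\Gamma(\cdot,t)|$, by Parseval. Times $t>t_0$ therefore contribute $O(t_0^{-1/2})$, uniformly in $L$ and $\eta$. The contribution of $t\le t_0$ is a bounded kernel. It has the same almost everywhere limit in both cases, by convergence of Riemann sums, and so converges in Hilbert–Schmidt norm. Symmetry and positivity follow from (3).

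For (6), take $k'=\mp k$, $\sigma'=\mp1$ and $\sigma''=-1$. The argument of $\delta_\eta$ vanishes there, and its gradient in $k'$ is $\nabla\omega(k)-\nabla\omega(l)$. The sum in the numerator is $a+b\sum_j|B_j(k)|^2|B_j(l)|^2$. By analyticity, both are nonzero for almost every $(k,l)$. The coarea formula then shows that a neighbourhood of this point makes a positive contribution as $\eta\to0$. ∎

We write $A=S^++S^-$ and $A'=S^+-S^-$. By (6) and Fatou's lemma, for every $\delta>0$ there is $\iota(\delta)>0$ with

$$\langle1_E,A1_{E'}\rangle\ge\iota(\delta)\quad\text{whenever }|E|,|E'|\ge\delta. \tag{7}$$

### 3.2. The limit $T\to0$

Here $L$ is fixed. In the coordinates $(\varpi^{1/2}y,\varpi^{-1/2}\dot y)$, the harmonic tangent flow is the orthogonal group $R_t=e^{t\varpi J}$. Here

$$J=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad\text{and we put}\qquad X_\mu=-\begin{pmatrix}0&0\\v_\mu v_\mu^*&0\end{pmatrix},\quad X_\mu(t)=R_{-t}X_\mu R_t,$$

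where $v_{(\alpha,x)}$ is column $x$ of $\varpi^{-1/2}B_\alpha^*$.

Let $Y$ be a matrix of $n$ independent tangent vectors. A smooth function $\psi(Y)$ is *admissible* if

- $\psi(YM)=\psi(Y)+2\log|\det M|$ for all invertible $M$;
- $\psi(e^{hJ}Y)=\psi(Y)$ for all real even Fourier multipliers $h$.

For a matrix $X$, put $(X\psi)(Y)=\frac d{ds}\psi(e^{sX}Y)|_{s=0}$. This depends only on the subspace $[Y]$ spanned by $Y$. Define

$$\mathcal L\psi=\int_0^\infty dt\sum_{\mu,\nu}\Gamma_{\mu\nu}(t)\,X_\nu\big(X_\mu(t)\psi\big).$$

**Lemma 2.** *Every sequence $T\to0$ has a subsequence, and an $R_t$-invariant probability measure $\rho$ on $n$-dimensional subspaces, such that $2\Sigma_n/T^2\to\int\mathcal L\psi\,d\rho$ for all admissible $\psi$.*

*Proof.* The minimum of $U$ is unique and nondegenerate. By Laplace's method, $z=(q,p)/\sqrt T$ converges to the harmonic Gaussian law, with all moments. Functions of $z$ below are cut off outside a fixed neighbourhood of $q=0$. This causes exponentially small errors.

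Regard $\xi_\mu$ as a polynomial in $z$. Absorb the mean of the quartic contribution to $U''$ by adding $3T\sum_\alpha g_\alpha c_{\alpha\alpha}(0,0)|B_\alpha|^2$ to $\varpi^2$ in the coordinates, in $R_t$ and in $X_\mu$. This change vanishes as $T\to0$. Equation (2) becomes

$$\dot Y=\Big[\varpi J+\sum_\mu\big(T\xi_\mu+T^2\zeta_\mu+O(T^3)\big)X_\mu\Big]Y,$$

with polynomials $\zeta_\mu(z)$. The generator of $z$ is $\mathcal O+T\mathcal O'+O(T^2)$, where $\mathcal O$ is the harmonic generator and $\mathcal O'$ is a polynomial vector field. All remainders are polynomially bounded in $z$.

Choose $[Y_0]$ uniformly and independently of the motion. Let $\mathsf P_T$ be a limit of the time-averaged laws of $(z_t,[Y_t])$, and let $\mathcal G$ be the joint generator. The function $\psi$ differs from $\log\det Y^*Y$ by a bounded function. Oseledets' theorem and Itô's formula thus give

$$\int\mathcal G\psi\,d\mathsf P_T=2\Sigma_n,\qquad\int\mathcal G\chi\,d\mathsf P_T=0$$

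for smooth functions $\chi(z,[Y])$ that are polynomial in $z$.

Take the corrector

$$\chi=\int_0^\infty\sum_\mu(e^{t\mathcal O}\xi_\mu)\,X_\mu(t)\psi\;dt .$$

It solves $(\mathcal O+\varpi J)\chi=-\sum_\mu\xi_\mu X_\mu\psi$, so the terms of order $T$ cancel in $\mathcal G(\psi+T\chi)$. Hence

$$\frac{2\Sigma_n}{T^2}=\int\Big[\sum_\nu\xi_\nu X_\nu\chi+\mathcal O'\chi+\sum_\mu\zeta_\mu X_\mu\psi\Big]d\mathsf P_T+O(T). \tag{8}$$

Pass to a weak limit $\mathsf P_0$. It annihilates $\mathcal O+\varpi J$, whose semigroup preserves our class of test functions. For a polynomial $h$ and a smooth function $h'$, therefore,

$$\int h(z)h'([Y])\,d\mathsf P_0=\int(e^{t\mathcal O}h)(z)\,h'([R_tY])\,d\mathsf P_0 .$$

The choice $h=1$ shows that the subspace marginal $\rho$ is invariant. Letting $t\to\infty$ shows that $\mathsf P_0$ is the product of the Gaussian law and $\rho$.

The first term of (8) now tends to $\int\mathcal L\psi\,d\rho$. In the other two terms, the Gaussian means of the coefficients do not depend on $x$. Their limits are thus combinations of $\int Z_\alpha\psi\,d\rho$, with $Z_\alpha=\sum_xX_{(\alpha,x)}$. By invariance of $\rho$ we may replace $Z_\alpha$ by the time average of $R_{-t}Z_\alpha R_t$. This average is $\frac12\beta_{\alpha\alpha}J$, which annihilates $\psi$. ∎

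### 3.3. Weighted volumes

For $r=(k,\sigma)$ with $\sigma=\pm1$, the vectors

$$\mathbf e_r(x)=(2N)^{-1/2}e^{i\sigma k\cdot x}(1,i\sigma)$$

form an orthonormal basis. They have momenta $\kappa_r=\sigma k$, and $R_t\mathbf e_r=e^{i\varpi_rt}\mathbf e_r$ with $\varpi_r=\sigma\varpi(k)$.

For a real function $\theta(k)$, define $D\mathbf e_{k,\sigma}=e^{\theta(k)}\mathbf e_{k,\sigma}$. The matrix $D$ is real and positive, and

$$f_\theta(Y)=\log\det(Y^*DY)$$

is admissible. Let $P$ be the orthogonal projection onto $[D^{1/2}Y]$. Since $P$ is real, its diagonal entry $w(k)=P_{rr}\in[0,1]$ does not depend on $\sigma$. We have $2\sum_kw(k)=n$. Differentiating $\theta$ in a direction $h$ gives

$$\partial_hf_\theta=2\sum_kh(k)w(k),\qquad 0\le\partial_h^2f_\theta=\operatorname{tr}\big(Ph(1-P)h\big)\le2N\|h\|_\infty^2 . \tag{9}$$

Define

$$F(\theta,w)=\big\langle e^{\theta}(1-w),A\,e^{-\theta}w\big\rangle+\big\langle w,A'(1-w)\big\rangle .$$

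**Lemma 3.** *Fix $K$. As $L\to\infty$, the time average of $(\mathcal Lf_\theta)(R_\tau Y)$ is $NF(\theta,w)+o(N)$, uniformly in $n$, $Y$ and $\|\theta\|_\infty\le K$.*

*Proof.* Constants may depend on $K$. Put

$$Q=D^{-1/2}PD^{-1/2},\qquad \tilde Q=D^{1/2}(1-P)D^{1/2},\qquad \Pi=QD.$$

Differentiating the determinant gives $Xf_\theta=2\operatorname{tr}(X\Pi)$ and

$$Z(Xf_\theta)=2\operatorname{tr}(XQZ^*\tilde Q)+2\operatorname{tr}\big(X(1-\Pi)Z\Pi\big). \tag{10}$$

We must therefore average expressions

$$\mathcal T_t=\sum_{\mu,\nu}\Gamma_{\mu\nu}(t)\operatorname{tr}\big(X_\mu(t)MX_\nu^\sharp M'\big).$$

Here $X^\sharp$ is $X$ or $X^*$, and the bounded matrices $M,M'$ are conjugated by $R_\tau$. We show that only their diagonal entries matter.

*Large $t$.* Each $X_\mu(t)$ has rank one, and its two factors are columns of uniformly bounded operators. The trace is thus a product of one entry from each of two matrices, whose Hilbert–Schmidt norms are at most $C\|M\|_{\rm HS}$ and $C\|M'\|_{\rm HS}$. Cauchy–Schwarz and (4) give $|\mathcal T_t|\le CN(1+t)^{-3/2}$. This also holds with $M,M'$ replaced by their diagonal parts.

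*Resonances.* Expand in the basis $\mathbf e_r$. By translation invariance and the first bound in (4),

$$\mathcal T_t=\frac1N\sum_{r_1,r_2,r_3,r_4}O(1)\,M_{r_2r_3}M'_{r_4r_1},$$

where the sum is restricted to $\kappa_{r_2}-\kappa_{r_3}=\kappa_{r_1}-\kappa_{r_4}$. Averaging over $\tau$ imposes the same relation on frequencies.

Group pairs of labels by their momentum difference $\kappa$ and frequency difference $s$. The class $(0,0)$ consists of the diagonal pairs. In any other class, the momentum $k$ of the second label satisfies

$$\big(\varpi(k+\kappa)^2-\varpi(k)^2-s^2\big)^2-4s^2\varpi(k)^2=0 .$$

The left side is a nonzero trigonometric polynomial. For $s=0$ this holds because $e(k)$ has no nonzero period on $\mathbb T^3$. For $s\ne0$ it holds because $\varpi^2$ has degree one in $k_1$ and cannot be a square. The degree is at most two in each variable, so there are $O(L^2)$ zeros on the grid.

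By Cauchy–Schwarz, all these classes together contribute at most

$$CN^{-1}L^2\|M\|_{\rm HS}\|M'\|_{\rm HS}=O(L^2).$$

Splitting the $t$ integral at $L^{1/2}$, we may replace $M,M'$ by their diagonal parts with total error $O(NL^{-1/4})$.

*Diagonal terms.* The entries of $X_\mu(t)$ are

$$X_{(\alpha,x)}(t)_{rr'}=\frac{i\sigma}{2N}\frac{\overline{B_\alpha(\kappa_r)}B_\alpha(\kappa_{r'})}{|\varpi_r\varpi_{r'}|^{1/2}}\,e^{i(\kappa_{r'}-\kappa_r)\cdot x+i(\varpi_{r'}-\varpi_r)t}.$$

In particular, $(X_\nu)_{r'r}=-\sigma\sigma'\overline{(X_\nu)_{rr'}}$. For $r=(k,\sigma)$ and $r'=(l,\sigma')$, consider

$$\int_0^\infty dt\sum_{\mu,\nu}\Gamma_{\mu\nu}(t)X_\mu(t)_{rr'}\overline{(X_\nu)_{rr'}} .$$

By (5), its sum over $\sigma=\sigma'$ is $S_L^-(k,l)/2N$, and its sum over $\sigma=-\sigma'$ is $S_L^+(k,l)/2N$. The diagonals of $Q,\tilde Q,\Pi$ are $e^{-\theta}w$, $e^\theta(1-w)$ and $w$. Substituting into (10) and applying Lemma 1 proves the claim. ∎

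## 4. Universality of Lyapunov spectra

We now show that (i) the limiting spectrum exists and solves a variational problem, (ii) its form is independent of the details of the potential, and (iii) it is curved unless the total rate of pair creation is the same for all phonons.

### 4.1. The limiting spectrum

For $y:\mathbb T^3\to[-1,1]$, write $y=y(k)$ and $y'=y(l)$, and put

$$
\begin{aligned}
I_1(y)&=\frac1{16}\lim_{\eta\to0}\iint\Big[S_\eta^+\,(y+y')^2+S^-_\eta\,(y-y')^2\Big]dk\,dl,\\
I_2(y)&=\frac1{16}\lim_{\eta\to0}\iint(S_\eta^++S_\eta^-)\Big(\sqrt{1-y^2}-\sqrt{1-y'^2}\Big)^2dk\,dl .
\end{aligned}
$$

The limits exist by Lemma 1. For $0\le u\le1$, define

$$G(u)=\inf\Big\{I_1(y)+I_2(y):\ |y|\le1,\ \int y=u\Big\}. \tag{11}$$

**Theorem 1.** *If $n/N\to1-u$, then*

$$\lim_{L\to\infty}\ \lim_{T\to0}\ \frac1{NT^2}\sum_{i=n+1}^N\lambda_i=G(u),$$

*where the inner limit may be either the upper or the lower limit. The function $G$ is convex. In the same sense,*

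$$\lambda_n/T^2\to G'(u)$$

*at every $u\in(0,1)$ where $G$ is differentiable, hence at all but countably many $u$.*

The function $G$ depends only on $(m,a,b)$, and multiplying $(a,b)$ by $s$ multiplies $G$ by $s^2$. The form of the spectrum therefore depends only on $m$ and the ratio $a:b$. **All unpinned models, including XY and 3DFPU, have exactly the same limiting form.**

*Proof.* For $0\le w\le1$, let

$$\mathcal E(w)=\big\langle\sqrt{w(1-w)},A\sqrt{w(1-w)}\big\rangle+\big\langle w,A'(1-w)\big\rangle .$$

This functional is uniformly continuous in the $L^1$ norm. Expanding the squares with $y=1-2w$ gives

$$\mathcal E(w)=\tfrac12\langle1,S^+1\rangle-2I_1(y)-2I_2(y). \tag{12}$$

Symmetrizing in $k,l$ and using the arithmetic–geometric mean inequality gives

$$F(\theta,w)\ge\mathcal E(w). \tag{13}$$

We shall prove

$$\frac{2\Sigma_n}{NT^2}\longrightarrow\mathcal E_*:=\sup\Big\{\mathcal E(w):\int w=\frac{1-u}2\Big\}. \tag{14}$$

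Subtracting (14) from its case $u=0$, and using (12) and $G(0)=0$, gives the first assertion. The others follow from the ordering of the $\lambda_i$ by taking difference quotients.

*Step 1: adaptive weights.* Fix $K$ and a dyadic partition of $\mathbb T^3$ into equal cubes. Let $\Theta$ be the set of functions with values in $[-K,K]$ that are constant on each cube. For $\theta\in\Theta$, replacing $w$ by its averages over the cubes changes $F(\theta,w)$ by at most some $\varepsilon$. Since $S^\pm$ are compact, $\varepsilon\to0$ as the partition is refined at fixed $K$.

For a smooth function $\Psi$ on $\Theta$ and $s=\pm L^{-2}$, define the admissible function

$$\psi(Y)=\frac1s\log\int_\Theta\exp\big\{s[f_\theta(Y)-2N\Psi(\theta)]\big\}\,d\theta .$$

Let $\pi_Y$ be the probability measure proportional to the integrand. It is unchanged under $Y\mapsto R_\tau Y$, and

$$Z(X\psi)=\int Z(Xf_\theta)\,d\pi_Y+s\operatorname{Cov}_{\pi_Y}(Zf_\theta,Xf_\theta).$$

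We have $|X_\mu(t)f_\theta|\le C_K$, because $X_\mu(t)$ has rank one. By (4), the covariance contributes $O(|s|NL)=o(N)$ to $\mathcal L\psi$. Lemmas 2 and 3 now show that each limit point of $2\Sigma_n/(NT^2)$ as $T\to0$ equals

$$\iint F(\theta,w)\,\pi_Y(d\theta)\,\rho(dY)+o(1). \tag{15}$$

For an upper bound, take $s>0$ and choose, for each $L$, a subspace $Y$ at which the inner integral is at least its mean. For a lower bound, take $s<0$ and choose one at which it is at most its mean.

By (9) and the Arzelà–Ascoli theorem, any subsequence has a further subsequence on which $(f_\theta-f_0)/2N$ converges in $C^1(\Theta)$ to a function $\phi$. Its $L^2$ gradient $w_\theta$ is the limit of the cube averages of $w$. In particular,

$$0\le w_\theta\le1,\qquad\int w_\theta=\frac{1-u}2 .$$

Since $|s|N=L\to\infty$, the measures $\pi_Y$ concentrate on the maximizers of $\phi-\Psi$ when $s>0$, and on its minimizers when $s<0$. Up to the error $\varepsilon$, it remains to bound $F(\theta,w_\theta)$ at these points.

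*Step 2: upper bound.* Take $\Psi(\theta)=\frac12\int\log(1+e^{2\theta})$. Let $\theta$ maximize $\phi-\Psi$, and write $w=w_\theta$.

On a cube with $|\theta|<K$, stationarity gives $w=(1+e^{-2\theta})^{-1}$. Hence

$$e^{-\theta}w=e^\theta(1-w)=\sqrt{w(1-w)} .$$

Where $\theta=K$, the one-sided condition gives $1-w\le e^{-2K}$. Where $\theta=-K$, it gives $w\le e^{-2K}$. In both cases $e^{-\theta}w$ and $e^\theta(1-w)$ are at most $e^{-K}$. As $A$ preserves positivity,

$$F(\theta,w)\le\mathcal E(w)+Ce^{-K}\le\mathcal E_*+Ce^{-K}.$$

Refining the partition and then letting $K\to\infty$ gives the upper bound in (14).

*Step 3: lower bound.* For $u=1$ it is enough that $\Sigma_n\ge0$. Otherwise, fix a dyadic step function $w_*$ with mean $(1-u)/2$ and values in $[d,1-d]$ for some $d>0$. Such functions approximate the supremum $\mathcal E_*$. Given $\delta>0$, choose $K$ so large that

$$d^2e^{2K}\iota(\delta)-\|A'\|\ge\mathcal E(w_*).$$

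Use a partition on whose cubes $w_*$ is constant, and take $\Psi(\theta)=\langle w_*,\theta\rangle$.

Let $\theta$ minimize $\phi-\Psi$, and write $w=w_\theta$. Then

$$\theta=K\ \text{ on }E=\{w<w_*\},\qquad\theta=-K\ \text{ on }E'=\{w>w_*\}.$$

If $\|w-w_*\|_1\le2\delta$, then (13) and continuity give $F(\theta,w)\ge\mathcal E(w_*)-o_\delta(1)$.

Otherwise $|E|,|E'|\ge\delta$, because $w$ and $w_*$ have the same mean. We have $e^\theta(1-w)\ge de^K$ on $E$ and $e^{-\theta}w\ge de^K$ on $E'$. By (7) and the choice of $K$, we obtain $F(\theta,w)\ge\mathcal E(w_*)$.

Refine the partition, let $\delta\to0$, and optimize over $w_*$. This proves (14). ∎

### 4.2. Straight and curved spectra

A straight spectrum vanishing at $i/N=1$ corresponds to a constant ratio $G(u)/u^2$. The next result shows that the spectrum can depart from this only upwards.

**Theorem 2.** *We have $G(u)>0$ for $u>0$, and exactly one of the following holds.*

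- **(S)** *The function $S^+1$ is almost everywhere constant. Then $G(u)=G(1)u^2$, and the spectrum is straight.*
- **(C)** *The function $S^+1$ is not almost everywhere constant. Then $G(u)/u^2$ is strictly increasing on $(0,1]$, and the spectrum is not straight on any interval ending at $i/N=1$.*

*Case (C) holds whenever $a=0$, in particular for XY and 3DFPU. For each $m>0$, it holds for all but at most two ratios $a:b$.*

*Proof.* The infimum in (11) is attained. Indeed, along a maximizing sequence for $\mathcal E$, take weak limits $w$ of $w_j$ and $v$ of $\sqrt{w_j(1-w_j)}$. Concavity gives $0\le v\le\sqrt{w(1-w)}$. Compactness of $S^\pm$ and positivity of $A$ then show that $w$ is a maximizer.

By (6), $I_1(y)=0$ forces $y=0$. Hence $G(u)>0$ for $u>0$.

If $S^+1\equiv r$, Cauchy–Schwarz applied to the $S^+$ term gives $I_1(y)\ge ru^2/4$. The constant function $y=u$ attains this value and has $I_2=0$. This proves (S).

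In general, for $0<t<1$,

$$\Big|\sqrt{1-t^2y^2}-\sqrt{1-t^2y'^2}\Big|=\frac{t^2|y^2-y'^2|}{\sqrt{1-t^2y^2}+\sqrt{1-t^2y'^2}}\le t^2\Big|\sqrt{1-y^2}-\sqrt{1-y'^2}\Big| .$$

For a minimizer $y$ at $u$, it follows that

$$G(tu)\le t^2I_1(y)+t^4I_2(y)\le t^2G(u).$$

Suppose that equality holds. Then $I_2(y)=0$, so $|y|$ is constant by (6). Moreover, $z=ty$ is a minimizer at $tu$, with $|z|\equiv z_0\in(0,1)$. The first variation of $I_2$ vanishes at $z$, so

$$z\,A1+A'z=h$$

for a constant $h$. Pairing with $z$ gives $h\,tu=8I_1(z)>0$. But the left side is nonpositive wherever $z=-z_0$, since $|A'z|\le z_0A1$. Thus $z\equiv z_0$, and $2z_0S^+1=h$ is constant. This proves strict monotonicity in case (C). Since $G(u)\le G(1)u^2$, a straight segment of $G'$ starting at $u=0$ would make $G(u)/u^2$ constant there, so no such segment exists.

Now let $a=0$, and let $\chi$ be the indicator of $|k|\le\epsilon$. Only $\alpha,\alpha'\ge1$ occur, so $|\beta_{\alpha\alpha'}(k)|\le C|k|$. The Fourier transform of $\chi\beta_{\alpha\alpha'}e^{i\omega t}$ is therefore $O(\epsilon^4)$ in $\ell^\infty$ and $O(\epsilon^{5/2})$ in $\ell^2$. By (4), $\Gamma(\cdot,t)$ is $O(t^{-3/4})$ in $\ell^2$ and $O(t^{-3/2})$ in $\ell^\infty$. The infinite-volume form of (5) gives

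$$\langle\chi,S^+1\rangle\le C\int_0^\infty\min\big(\epsilon^4t^{-3/4},\,\epsilon^{5/2}t^{-3/2}\big)\,dt\le C\epsilon^{7/2}.$$

A constant $S^+1$ would be positive by (6) and would give order $\epsilon^3$. Hence (C) holds.

Finally, fix $m>0$ and choose $\chi$ of mean zero with $\langle\chi,S^+1\rangle\ne0$ at $(a,b)=(0,1)$. This pairing is a nonzero quadratic form in $(a,b)$, and it vanishes in case (S). It has at most two zero directions. ∎

## 5. 3DFPU and SW models without a heat bath

We now show that the scale $T^2$ also bounds the exponents of the deterministic lattice, however large it is. Estimating only the size of the fluctuations of $U''$ gives $O(T)$. The improvement comes from dispersion of tangent waves and needs no mixing property of the motion.

**Theorem 3.** *Let $V=\frac{m^2}2r^2+\frac a4r^4$ and $W=\frac12r^2+\frac b4r^4$, with $a,b\ge0$, and $a=0$ if $m=0$. Let $\lambda_i$ be the exponents of the Hamiltonian flow, with initial point drawn from the Gibbs measure. For all sufficiently small $T$ and all $L\ge T^{-2}$,*

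$$\frac1N\,\mathbb E\sum_{i=1}^N\lambda_i\le CT^2|\log T|^3 .$$

By Pesin's formula, the left side is the Kolmogorov–Sinai entropy per site.

*Proof.* In this section we redefine

$$\varpi^2=\mathbb E\,U''(q),\qquad\xi_{(\alpha,x)}=3g_\alpha T^{-1}\big[(B_\alpha q)_x^2-\mathbb E(B_\alpha q)_x^2\big],$$

and construct $R_t$, $X_\mu(t)$ and the correlations $\Gamma$ from these. In the frame rotating with $R_t$, the tangent equation is exactly

$$\dot Y=TZ_tY,\qquad Z_t=\sum_\mu\xi_\mu(t)X_\mu(t).$$

Put $\|M\|^2=N^{-1}\mathbb E\operatorname{tr}M^*M$ and $\ell=|\log T|$.

*Step 1: integrals of $Z$.* Since $U''\ge\omega^2$, the Brascamp–Lieb inequality [15] gives

$$\operatorname{Var}f\le T\,\mathbb E|\omega^{-1}\nabla f|^2$$

for smooth $f(q)$ of polynomial growth. The operators $\omega^{-1}B_\alpha^*$ are uniformly bounded. We obtain first $\mathbb E(B_\alpha q)_x^2\le CT$, and then $\operatorname{Var}\sum_\mu h_\mu\xi_\mu\le C\sum_\mu h_\mu^2$.

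By stationarity and Cauchy–Schwarz, the matrix $\Gamma(t)$ has bounded operator norm for every $t$. In particular, its columns are bounded in $\ell^2$. Furthermore,

$$\operatorname{tr}X_\mu(t)^*X_\nu(t')=K_{\mu\nu}(t-t')^2,\qquad K_{\mu\nu}(t)=v_\mu^*\cos(\varpi t)\,v_\nu .$$

The columns of $K(t)$ are also bounded in $\ell^2$. By cubic symmetry, $\varpi^2=m_T^2+(1+O(T))e$, where $m_T^2=m^2+O(T)$, and $m_T=0$ if $m=0$. Lemma A with $r=1$, after rescaling time, gives $|K_{\mu\nu}(t)|\le C/(1+|t|)$ for $|t|\le L$. Therefore

$$\big|N^{-1}\mathbb E\operatorname{tr}Z_t^*Z_{t'}\big|\le\frac C{1+|t-t'|}\qquad(|t-t'|\le L).$$

Integrating, for time intervals $I$,

$$\|Z_t\|\le C,\qquad\Big\|\int_IZ_t\,dt\Big\|\le C\sqrt{\ell|I|}\quad(|I|\le T^{-2}). \tag{16}$$

*Step 2: dyadic summation.* Let $P_t$ be the orthogonal projection onto $[Y_t]$. Then

$$\dot P=T\big[(1-P)ZP+PZ^*(1-P)\big],\qquad\frac d{dt}\log\operatorname{vol}Y=T\operatorname{tr}(ZP).$$

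Define $a_j$ by $\sup_t\|P_{t+2^j}-P_t\|=T\sqrt{2^j\ell}\;a_j$. Take $I=[t,t+2^j]$ with $2^j\le T^{-2}$, and let $M_s$ be either $P_s$ or $P_sP_t(1-P_s)$. Both are 2-Lipschitz functions of $P_s$ in Hilbert–Schmidt norm.

We decompose $M$ as in Young's construction of integrals. Let $s_i$ be the last point of $t+2^i\mathbb Z$ not exceeding $s$. Then

$$M_s-M_t=(M_s-M_{s_0})+\sum_{0\le i<j}(M_{s_i}-M_{s_{i+1}}).$$

The first term has norm $O(T)$. The $i$-th term of the sum is constant on each of $2^{j-i}$ intervals of length $2^i$, and has norm at most $2T\sqrt{2^i\ell}\,a_i$. By (16) and Cauchy–Schwarz,

$$\Big|\frac1N\mathbb E\int_I\operatorname{tr}\big(Z_s(M_s-M_t)\big)ds\Big|\le CT\,2^j\ell\Big(1+\sum_{i<j}a_i\Big). \tag{17}$$

*Step 3: closing the estimate.* The equation for $P$ gives

$$\operatorname{tr}(P_{t+2^j}-P_t)^2=-4T\int_I\operatorname{tr}\big(Z_sP_sP_t(1-P_s)\big)\,ds .$$

Apply (17) with $M_s=P_sP_t(1-P_s)$, for which $M_t=0$. This yields $a_j^2\le C(1+\sum_{i<j}a_i)$, and induction gives $a_j\le C(1+j)$.

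Finally, take $M_s=P_s$ and the largest $j$ with $2^j\le T^{-2}$. By (16) and (17), the mean growth rate of $\log\operatorname{vol}Y$ per site on $I$ is at most

$$CT\Big(\sqrt{\ell\,2^{-j}}+T\ell(1+j)^2\Big)\le CT^2\ell^3 .$$

Sum over consecutive intervals, starting from a uniformly chosen subspace of half the phase-space dimension. Oseledets' theorem gives the result. ∎

## 6. Summary and discussions

We have derived a universal curved Lyapunov spectrum in the regime where quadratic terms dominate. Formula (11) covers the whole range of $i/N$ and replaces the adjustable vertical scale by the factor $T^2$. It makes the agreement between XY and 3DFPU exact in the limit considered. It also identifies the cause of the curvature: different phonons take part in pair creation at different total rates.

Theorems 1 and 2 take $T\to0$ before $L\to\infty$. Thus $\lambda_i\ll\gamma$, and the $\lambda_i$ describe the splitting of the damped spectrum about $-\gamma/2$. The same proofs apply if the shift $\gamma^2/4$ is removed from (2), which gives the ordinary Hamiltonian linearized equation along the thermal orbit.

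We conjecture that (11) also holds for the isolated lattice with $L\to\infty$ first. In that setting we have proved only the upper bound of Theorem 3.

Some questions about the other models of [3] remain. For SW and LO, Theorem 1 gives the limiting spectrum, but we have not decided whether $S^+1$ is constant. We do not claim that curves with different $m$ coincide. The double-well model has a cubic term at its minima and is not covered.

## Appendix. Decay of harmonic waves

Let $\varpi^2=\mu_0+e(k)$. In the pinned case, $\mu_0$ lies in a compact subset of $(0,\infty)$. In the unpinned case, $-1/(4L^2)\le\mu_0\le0$.

**Lemma A.** *Let $r\in\{1,2\}$, and suppose that $|h^{(j)}(e)|\le C_j\varpi^{-r-2j}$ for all $j\ge0$, wherever $\varpi\ge1/L$. For large $L$ and $1\le t\le L^2$,*

$$\sup_x\Big|\frac1N\sum_ke^{ik\cdot x\pm it\varpi}B_\alpha\overline{B_{\alpha'}}\,h(e(k))\Big|\le C(1+t/L)^3\,t^{-(5-r)/4}.$$

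*Proof.* Put $\epsilon=t^{-1/4}\ge L^{-1/2}$. In the unpinned case, remove the modes with $\varpi\lesssim\epsilon$ by a smooth cutoff in $e$. They form a fraction $O(\epsilon^3)$ of all modes and contribute $O(\epsilon^{5-r})$.

By Poisson summation, the remainder is the sum over $x'\in x+L\mathbb Z^3$ of the corresponding integrals over $\mathbb T^3$. Since $\nabla\varpi$ is bounded, the phase is nonstationary for $|x'|\ge Ct$. Each integration by parts then gains a factor $(\epsilon|x'|)^{-1}\le|x'|^{-3/4}$, so these terms sum to $O(t^{-1})$. There remain $O((1+t/L)^3)$ terms.

The factors $B_\alpha$ only produce finite differences in $x'$. It is therefore enough to bound $\int e^{ik\cdot x'}g(e(k))\,dk$, where $g$ is $he^{\pm it\varpi}$ with the cutoff, extended smoothly with compact support in $e$. Fourier inversion in $e$ bounds this by

$$C\int|\hat g(\tau)|\prod_{j=1}^3|J_{x'_j}(2\tau)|\,d\tau ,$$

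where $J_n$ is the Bessel function.

Split $g$ dyadically according to $\varpi\asymp d$, with $\epsilon\lesssim d\lesssim1$. On each piece the amplitude and its total variation are $O(d^{-r})$, and $|\partial_e^2(t\varpi)|\asymp td^{-3}$. Van der Corput's lemma gives

$$|\hat g(\tau)|\le Ct^{-1/2}\sum_dd^{3/2-r}.$$

This is $O(t^{-1/2})$ for $r=1$ and $O(t^{-3/8})$ for $r=2$.

For $|\tau|\le ct$, the phase in $\hat g$ has derivative at least $ct/d$ in absolute value. Each integration by parts gains $(td)^{-1}\le Ct^{-3/4}$, so this range contributes $O(t^{-1})$.

For the other range, use the classical bound $|J_n(\tau)|\le C|\tau^2-n^2|^{-1/4}$, which is uniform in the integer $n$ and follows from the uniform Airy approximation [16]. With Hölder's inequality it gives

$$\int_{|\tau|\ge ct}\prod_{j=1}^3|J_{x'_j}(2\tau)|\,d\tau\le Ct^{-1/2}.$$

Each remaining term is thus $O(t^{-1})$ for $r=1$ and $O(t^{-7/8})$ for $r=2$. ∎

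To obtain the second bound in (4), take $r=2$ and $h=\omega^{-2}(1\mp i\gamma/2\varpi)$. The factor $e^{-t/2L}$ absorbs $(1+t/L)^3$, so $|c_{\alpha\alpha'}(x,t)|\le Ct^{-3/4}$ for $1\le t\le L^2$. For $t>L^2$, the exponential factor alone suffices.

## References

[1] R. Livi, A. Politi and S. Ruffo, J. Phys. A **19** (1986) 2033; R. Livi, A. Politi, S. Ruffo and A. Vulpiani, J. Stat. Phys. **46** (1987) 147.

[2] J.-P. Eckmann and C. E. Wayne, J. Stat. Phys. **50** (1988) 853.

[3] Y. Y. Yamaguchi, *New universality of Lyapunov spectra in Hamiltonian systems*, arXiv:chao-dyn/9705008.

[4] M. Malishava and S. Flach, Phys. Rev. Lett. **128** (2022) 134102; A. Patra and S. Flach, arXiv:2603.22806.

[5] L. Casetti, R. Livi and M. Pettini, Phys. Rev. Lett. **74** (1995) 375; T. Dauxois, S. Ruffo and A. Torcini, arXiv:cond-mat/9803001.

[6] D. Stanford, JHEP **10** (2016) 009; S. Grozdanov, K. Schalm and V. Scopelliti, arXiv:1804.09182.

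[7] R. A. Römer and H. Schulz-Baldes, *The random phase property and the Lyapunov spectrum for disordered multi-channel systems*, arXiv:0910.5808.

[8] C. Sadel and H. Schulz-Baldes, Ann. Probab. **38** (2010) 2224.

[9] A. Grabsch, *Exact Lyapunov spectrum and localization length of the multichannel disordered Schrödinger equation*, arXiv:2611.34455.

[10] L. Arnold, G. Papanicolaou and V. Wihstutz, SIAM J. Appl. Math. **46** (1986) 427.

[11] T. McKenzie and M. Sabri, Commun. Math. Phys. **403** (2023) 1477.

[12] F. Barthe, Invent. Math. **134** (1998) 335.

[13] U. Dressler, Phys. Rev. A **38** (1988) 2103.

[14] H. Spohn, J. Stat. Phys. **124** (2006) 1041.

[15] H. J. Brascamp and E. H. Lieb, J. Funct. Anal. **22** (1976) 366.

[16] F. W. J. Olver, *Asymptotics and Special Functions* (Academic Press, 1974), chapter 11.
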